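\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\TT}{\mathbb T}\newcommand{\EE}{\mathbb E}
\newcommand{\OO}{\mathfrak O}\newcommand{\frkp}{\mathfrak p}\newcommand{\frkc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}\newcommand{\Mbar}{\overline{\mathcal M}}
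\newcommand{\bL}{\mathbf L}\newcommand{\e}{\mathbf e}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SP}{\mathrm{Sp}}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Harder's conjecture with multiplicities]{Harder's conjecture for all primes above the weight, with multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k\ge 3$, let $j\ge 2$ be even, and let $f$ be a primitive form of level one and weight $w=2k+j-2$. We prove Harder's conjecture for $f$ at every prime $\frkp$ of residue characteristic $p>w$. There is no further hypothesis; in particular, $f$ may be congruent to an Eisenstein series modulo $\frkp$. We also treat prime powers: the full power of $\frkp$ in the algebraic part of $L(k+j,f)$ divides the index of the Eisenstein ideal of $f$ in the Hecke algebra of cusp forms of weight $(k+j,k)$ for $\SP_2(\ZZ)$. The proof gives a lower bound for the denominator of an Eisenstein class in the first coherent cohomology of the Siegel threefold.
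\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Harder \cite{Ha08} predicted that large prime divisors of a critical value of an elliptic cusp form give congruences for vector valued Siegel cusp forms of degree two. In this paper we prove this for all primes larger than the weight, and we take the multiplicity of the prime into account.

Throughout, $k\ge3$ is an integer, $j\ge 2$ is an even integer, $w=2k+j-2$, and $f=\sum a(n,f)\e(n\tau)$ is a primitive form in $S_w(\SL_2(\ZZ))$. We write $\bL(s,f)$ for the algebraic part of a critical value with respect to the periods of integral cohomology (see Section 3).

\begin{conjecture}[{\cite{Ha08}, \cite[Conjecture 5.1]{HCII}}]\label{conj}
Let $\frkp$ be a prime of $\QQ(f)$ above a prime number $p>w$. If $\frkp$ divides $\bL(k+j,f)$, then there are a Hecke eigenform $F\in S_{(k+j,k)}(\SP_2(\ZZ))$ and a prime $\frkp'\mid\frkp$ of $\QQ(f)\QQ(F)$ such that
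\begin{equation}\tag{H}
L_\ell(X,F,\mathrm{Sp})\equiv L_\ell(X,f)(1-\ell^{k-2}X)(1-\ell^{k+j-1}X)\mod\frkp'
\end{equation}
for every prime number $\ell$.
\end{conjecture}

Chenevier and Lannes \cite{CL19} proved Harder's original example $(k,j,p)=(10,4,41)$. Further examples are due to Atobe, Chida, Ibukiyama, Katsurada and Yamauchi \cite{HCI}, and to Katsurada and Lee \cite{KL}. In \cite[Theorems 5.5, 5.7 and 5.9]{HCII}, the five authors proved (H) for $k$ even and $j\equiv0 \bmod 4$ under six additional conditions (C.3)--(C.8). These concern a Fourier coefficient of a Klingen-Eisenstein series of degree four, congruences between $f$ and other cusp forms, the image of its Galois representation, cyclotomic class groups, zeta values, and four other critical values of $f$. Recently Katsurada and Takeda \cite{KT} treated all $k\ge4$ and all even $j\ge 2$ by means of $\mathrm U(2,2)$. They still assume a large Galois image, the absence of congruences for $f$, and $p\nmid\zeta(-1-j)$, and they impose four conditions involving an auxiliary imaginary quadratic field. All these results are stated modulo the first power of the prime.

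Let $\OO$ be the ring of integers of a sufficiently large finite extension of $\QQ(f)_\frkp$. Let $\TT_{k,j}$ be the $\OO$-algebra generated by the operators $T(\ell)$, $\ell\ne p$, on $S_{(k+j,k)}(\SP_2(\ZZ))$, and let $I_f$ be its ideal generated by the elements
\[T(\ell)-a(\ell,f)-\ell^{k-2}-\ell^{k+j-1}\qquad(\ell\neq p).\]

\begin{theorem}[cf. Theorems \ref{th.ideal} and \ref{th.harder}]
Conjecture \ref{conj} is true. More precisely, let $p>w$ and suppose that $\frkp$ divides $\bL(k+j,f)$. Then there is a surjection of $\OO$-algebras
\[\TT_{k,j}/I_f\longrightarrow \OO/\bL(k+j,f)\OO .\]
\end{theorem}

The period-free form \cite[Conjecture 5.2]{HCII} follows in its whole range. The theorem includes the primes at which the residual representation of $f$ is reducible, and Section 10 shows that it is not vacuous there. We do not treat $p\le w$ or $j=0$, and we give no upper bound for $\TT_{k,j}/I_f$.

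We now explain the method. We follow Harder's idea that the congruence should come from the denominator of an Eisenstein class, but we work with the coherent $H^1$ in weight $(k+j,4-k)$. There, a vanishing theorem of Lan and Suh removes the difficulty with torsion. The Eisenstein series of weight $j+2$ defines a polar part along the locus of products of elliptic curves, hence an integral class $\frkc$ in this group. The boundary value of $\frkc$ involves $\zeta(-1-j)L(k+j,f)$, so the main task is to bound the divisibility of the Hecke translates of $\frkc$. If such a class vanishes modulo a power of $\frkp$, its polar part belongs to a meromorphic modular form modulo that power. We compute the Fourier coefficients of this form at indefinite matrices by wall-crossing, and pair one Fourier-Jacobi coefficient with an Eisenstein series of half-integral weight. The resulting obstruction is a product of three $L$-values twisted by one character, and we show that these can be made units simultaneously.

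Several ingredients have known origins. The Gysin map from the locus of products was studied in characteristic zero by Petersen \cite{Pe16}. Wall-crossing for meromorphic forms appears in \cite{Bo98, DMZ}, and the obstruction given by holomorphic forms of dual weight is that of \cite{Bo99}. The series in Section 6 is modelled on the theta lift from $\mathrm O(2,2)$. The sources of the non-vanishing argument are given in Appendix A.

Sections 2, 3 and 4 contain what we need about coherent cohomology, $L$-values and Galois representations. The main results are stated in Section 5. Section 6 treats meromorphic modular forms, and Section 7 the Eisenstein series of half-integral weight. We bound the denominator in Section 8 and deduce the congruences in Section 9. Section 10 contains examples. The non-vanishing modulo $\frkp$ is proved in Appendix A.

\smallskip
{\sc Notation.} We fix a prime $p>w$ and an isomorphism $\CC\simeq\bar\QQ_p$ which induces $\frkp$ on $\QQ(f)$. Since $w\ge12$, we have $p\ge 13$. The words \emph{integral} and \emph{unit}, and the valuation $\ord$, refer to this isomorphism. We write $x\sim y$ if $x$ is a unit multiple of $y$. Let $K$ be a finite extension of $\QQ_p$, enlarged when necessary, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We put $\e(x)=\exp(2\pi ix)$, $\kappa=k-2$, so that $w=2\kappa+j+2$, and
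\[g(\tau)=\sum_{t\ge0}g_t\,\e(t\tau)=\frac{\zeta(-1-j)}2+\sum_{t\ge1}\sigma_{j+1}(t)\e(t\tau).\]
The $g_t$ are integral. We set $g_t=0$ for $t\notin\ZZ_{\ge0}$. For a ring $R$, let $V_R$ be the module of homogeneous polynomials of degree $w-2$ in $u={}^t(u_1,u_2)$ over $R$. The representation $V_\FF$ of $\SL_2(\FF_p)$ is irreducible, and we identify $V_\OO$ with its dual as an $\SL_2(\ZZ)$-module. A symmetric matrix $T$ is identified with the quadratic form $T[u]={}^tuTu$. We put $\langle T,Y\rangle=\tr(TY)$ and $q^T=\e(\langle T,Z\rangle)$, where $Z=\left(\begin{smallmatrix}\tau&z\\z&\tau'\end{smallmatrix}\right)$.

\section{Siegel modular forms and coherent cohomology}

A modular form of weight $(a,b)$ for $\SP_2(\ZZ)$ is a function $F(Z;u)$, homogeneous of degree $a-b$ in $u$, such that
\[F(\gamma Z;u)=\det(CZ+D)^bF(Z;{}^t(CZ+D)u)\qquad\text{for }\gamma=\left(\begin{smallmatrix}*&*\\C&D\end{smallmatrix}\right)\in\SP_2(\ZZ).\]
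Its Fourier coefficients satisfy $a(T[A],F)(u)=(\det A)^ba(T,F)(Au)$ for $A\in\GL_2(\ZZ)$. On $S_{(k+j,k)}(\SP_2(\ZZ))$ we normalize $T(\ell)$ and $L_\ell(X,F,\mathrm{Sp})$ as in \cite[Section 3]{HCII}.

Let $\TT$ be the polynomial ring over $\OO$ in the $T(\ell)$, $\ell\ne p$. An eigenform $F$ defines a character $\lambda_F$ of $\TT$. For normalized eigenforms $f',g'$ for $\SL_2(\ZZ)$ of weights $w$ and $j+2$, we define a character by
\[\lambda_{f',g'}(T(\ell))=a(\ell,f')+\ell^{\kappa}a(\ell,g').\]
We put $\lambda_f=\lambda_{f,g}$, so that $\lambda_f(T(\ell))=a(\ell,f)+\ell^{k-2}+\ell^{k+j-1}$.

Let $\cA$ be the moduli stack of principally polarized abelian surfaces over $\OO$. Let $\cX=\Mbar_2$ be its standard toroidal compactification, $\cD=\cX\setminus\cA$ the boundary and $\EE$ the Hodge bundle. We put
\[\cE=\Sym^{w-2}\EE\otimes(\det\EE)^{4-k}.\]
This is the bundle of modular forms of weight $(k+j,4-k)$. Since $p\nmid\#\SP_2(\FF_3)$, its cohomology can be computed by taking invariants at level $3$. The ring $\TT$ acts compatibly on $H^1(\cX,\cE)$ and $H^1(\cA,\cE)$, where $T(\ell)$ is $\ell^{k+j-1}$ times the sum over the cosets. The usual triangular coset representatives give, on Fourier series of this weight,
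\begin{equation}\label{eq.hecke}
a(T,F|T(\ell))=\ell^{\kappa}a(\ell T,F)+\ell^{w-2}\sum_{\Lambda}a_\Lambda(T/\ell,F)+\ell^{\kappa+j+1}a(T/\ell,F).
\end{equation}
Here $\Lambda=A\ZZ^2$, with $\det A=\ell$, runs over the sublattices of index $\ell$, and $a_\Lambda(S,F)(u)=a(S[A],F)(A^{-1}u)$. For square-free $n$ prime to $p$ we put
\[U_n=\prod_{\ell\mid n}\bigl(T(\ell)-\ell^\kappa g_\ell\bigr).\]
Let $H^1_!$ be the image of $H^1(\cX,\cE(-\cD))$ in $H^1(\cX,\cE)$.

\begin{proposition}\label{prop.inner}
The action of $\TT$ on $H^1_!\otimes K$ is semisimple. Each character $\lambda$ occurring in it is either $\lambda_F$ with $F\in S_{(k+j,k)}(\SP_2(\ZZ))$, or $\lambda_{f',g'}$ with $f'$ and $g'$ cuspidal. In both cases $|\lambda(T(\ell))|\le4\ell^{(w-1)/2}$.
\end{proposition}
\begin{proof}
By \cite[Theorem VI.5.5]{FC90}, $H^1_!\otimes\CC$ is the graded piece of degree $k+j-1$ of the Hodge filtration on the inner cohomology $H^3_!(\cA_\CC,\mathbb V_{k+j-3,k-3})$. This group is determined in \cite[Theorem 2.1 and Section 4]{Pe15}. It equals the cuspidal cohomology, and for $j>0$ it is the sum of the contributions of the eigenforms $F$ and of the endoscopic lifts of the pairs $(f',g')$. The bound is the Ramanujan bound of Deligne and Weissauer \cite{We05}.
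\end{proof}

We use the following case of the vanishing theorem of Lan and Suh \cite[Corollary 7.24]{LS13}. The explicit form is given in \cite[Section 5]{CG20}.

\begin{theorem}\label{th.LS}
If $a+b\ge6$ and $2\le a-b\le p-2$, then
\[H^i\bigl(\cX_\FF,\Sym^{a-b}\EE\otimes(\det\EE)^b(-\cD)\bigr)=0\qquad\text{for } i>1.\]
\end{theorem}

For $\cE$ we have $a+b=j+4$ and $a-b=w-2$. Hence $H^2(\cX,\cE(-\cD))=0$.

In the cone of positive definite matrices $Y$, we call a $\GL_2(\ZZ)$-translate of the set of diagonal matrices a \emph{wall}, and a component of the complement of the walls a \emph{chamber}. This is the Farey tessellation, and its dual graph is a tree. Let $\cF\subset\cD$ be the reduced fibre over the zero-dimensional cusp. It is the quotient by $\GL_2(\ZZ)$ of a tree of projective lines, with one line for each wall and one triple point for each chamber. On this tree $\cE$ is constant with fibre $V_\OO$, and the structure sheaf has only constant sections and no higher cohomology. Thus restriction to $\cF$ is a map
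\[\partial:H^1(\cX,\cE)\longrightarrow H^1(\cF,\cE)=H^1(\GL_2(\ZZ),V_\OO\otimes{\det}^k).\]
The target is an eigenspace of $\mathrm{diag}(-1,1)$ in $H^1(\SL_2(\ZZ),V_\OO)$. Analytically, $\partial$ restricts a class to the Siegel parabolic subgroup and takes the constant Fourier coefficient (cf. \cite{HZ94}). By the case $T=0$ of \eqref{eq.hecke},
\begin{equation}\label{eq.equiv}
\partial\circ U_\ell=T_\ell\circ\partial,
\end{equation}
where $T_\ell$ is the elliptic Hecke operator of weight $w$.

\begin{lemma}\label{lem.boundary}
The kernel of $\partial$ is $H^1_!$, and the cokernel of $\partial$ is torsion-free.
\end{lemma}
\begin{proof}
By Theorem \ref{th.LS}, the map $H^1(\cX,\cE)\to H^1(\cD,\cE)$ is surjective, and its kernel is $H^1_!$. Let $\mathcal I$ be the ideal of $\cF$ in $\cD$. It suffices to show that $H^1(\cD,\mathcal I\cE)=0$ and that $H^2(\cD,\mathcal I\cE)$ is torsion-free.

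The divisor $\cD$ has normal crossings, its singular locus is $\cF$, and its normalization is $[\Mbar_{1,2}/S_2]$. The inverse image of $\cF$ is the fibre of $\pi:\Mbar_{1,2}\to\Mbar_{1,1}$ over $\infty$. Hence $H^i(\cD,\mathcal I\cE)$ is a direct summand of $H^i(\Mbar_{1,2},\cE(-\pi^*\infty))$.

Let $\omega$ be the Hodge bundle of $\Mbar_{1,1}$. On $\Mbar_{1,2}$ there is an exact sequence $0\to\pi^*\omega\to\EE\to\mathcal O\to0$. Its class in $\omega\otimes R^1\pi_*\mathcal O=\mathcal O$ is a constant. This constant is a unit, because on a smooth fibre it is the class of the universal vector extension. So $\cE$ has a filtration with graded pieces $\pi^*\omega^i$, $4-k\le i\le k+j$, and the connecting maps $\pi_*\pi^*\omega^i\to R^1\pi_*\pi^*\omega^{i+1}$ are unit multiples of the integers $1,\dots,w-2$. They are isomorphisms, so that
\[\pi_*\cE=\omega^{k+j},\qquad R^1\pi_*\cE=\omega^{3-k}.\]
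On $\Mbar_{1,1}$ the groups $H^1(\omega^{k+j}(-\infty))$ and $H^0(\omega^{3-k}(-\infty))$ vanish, both over $\OO$ and over $\FF$. Therefore $H^1(\Mbar_{1,2},\cE(-\pi^*\infty))=0$, and $H^2(\Mbar_{1,2},\cE(-\pi^*\infty))=H^1(\omega^{3-k}(-\infty))$ is torsion-free.
\end{proof}

\section{Special values of $L$-functions}

An $R$-valued \emph{modular symbol} $\varphi$ assigns to $x,y\in\mathbb P^1(\QQ)$ a linear form $\varphi(x,y)$ on $V_R$, so that $\varphi(x,y)+\varphi(y,y')=\varphi(x,y')$. Matrices act by $(\varphi|\gamma)(x,y)(P)=\varphi(\gamma x,\gamma y)(P\circ\gamma^{-1})$. The $\SL_2(\ZZ)$-invariant symbols form the group $H^1_c(\SL_2(\ZZ),V_R)$. Such a symbol has a class in $H^1(\SL_2(\ZZ),V_R)$, given by $\gamma\mapsto\varphi(\infty,\gamma\infty)$. The symbols with class zero are the multiples of the boundary symbol $P\mapsto P(y)-P(x)$, where cusps are represented by primitive vectors.

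We decompose the symbol of $f$ into eigenvectors of $\mathrm{diag}(-1,1)$:
\[\int_x^yf(\tau)P(\tau,1)\,d\tau=\Omega_+\varphi^+(x,y)(P)+\Omega_-\varphi^-(x,y)(P).\]
The signs are chosen so that $\varphi^\pm(0,\infty)(u_1^{s-1}u_2^{w-1-s})=0$ unless $(-1)^s=\pm1$. The \emph{periods} $\Omega_\pm$ are chosen so that the class $\delta^\pm$ of $\varphi^\pm$ is a primitive element of the free $\OO$-module $H^1(\SL_2(\ZZ),V_\OO)$. They are unique up to units. For $1\le s\le w-1$ and a primitive character $\chi$ of conductor $N$ prime to $p$, we put
\[\bL(s,f,\chi)=\frac{(2\pi)^{-s}\Gamma(s)L(s,f,\chi)}{\Omega_\pm},\qquad \pm1=\chi(-1)(-1)^s.\]
We have left out the Gauss sum and the power of $i$, which are units. We omit $\chi$ if it is trivial.

The group $H^1(\left(\begin{smallmatrix}1&\ZZ\\0&1\end{smallmatrix}\right),V_\OO)$ is torsion-free, since $p>w$. Hence $\delta^\pm$ is the class of an $\OO$-valued symbol $\tilde\varphi^\pm$ of the same sign, and $\tilde\varphi^\pm-\varphi^\pm$ is a multiple of the boundary symbol. The Mellin transform now shows that
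\begin{equation}\label{eq.integral}
\bL(s,f)\in\OO\qquad\text{for }2\le s\le w-2,
\end{equation}
and that for $\chi\neq1$
\begin{equation}\label{eq.birch}
\bL(s,f,\chi)\sim\sum_{a\bmod N}\bar\chi(a)\,\tilde\varphi^\pm\Bigl(\infty,\frac aN\Bigr)\Bigl(\bigl(u_1-\frac aNu_2\bigr)^{s-1}u_2^{w-1-s}\Bigr).
\end{equation}
Indeed, the boundary symbol contributes zero in \eqref{eq.integral}, and its value in \eqref{eq.birch} does not depend on $a$. Let $(\ ,\ )$ be the Petersson product. Its expression as a cup product (cf. \cite{Hi81}) gives
\begin{equation}\label{eq.cup}
\delta^+\cup\delta^-\sim\frac{(f,f)}{\Omega_+\Omega_-}.
\end{equation}

The next proposition is proved in Appendix A.

\begin{proposition}\label{prop.nonvanishing}
There are $\nu\ge2$ and a primitive character $\chi$ modulo $3^\nu$ with $\chi(-1)=(-1)^\kappa$ such that $L(1-\kappa,\bar\chi)$, $\bL(w-1,f,\chi)$ and $\bL(j+2,f,\bar\chi)$ are units.
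\end{proposition}

\section{Galois representations}

Let $G_\QQ$ be the absolute Galois group of $\QQ$ and $\chi_p$ the cyclotomic character. A bar denotes the semisimplified reduction.

\begin{theorem}\label{th.galois}
Let $F$ be a Hecke eigenform in $S_w(\SL_2(\ZZ))$ or in $S_{(k+j,k)}(\SP_2(\ZZ))$. There is a representation $\rho_F$ of $G_\QQ$ over $K$, unramified outside $p$, with $\det(1-X\rho_F(\mathrm{Frob}_\ell))=L_\ell(X,F,\mathrm{Sp})$ for $\ell\ne p$. It is crystalline at $p$ with Hodge-Tate weights in $[0,w-1]$, and $L_p(X,F,\mathrm{Sp})$ is the reversed characteristic polynomial of the Frobenius on $D_{\rm crys}(\rho_F^\vee)$. In the elliptic case $\rho_F$ is irreducible, and the restriction of $\bar\rho_F$ to inertia at $p$ is $1\oplus\bar\chi_p^{w-1}$ or a sum of two characters of level two.
\end{theorem}

For degree two see \cite{We05}, and for the statement at $p$ see \cite{Ur05}, or apply \cite[Theorem 2.1.1]{BGGT14} to the transfer to $\GL_4$ \cite{Ar13}. For the last assertion see \cite[Section 2]{Ed92}. Our representations are dual to those of \cite[Theorem 4.4]{HCII}. We define $\rho_{g'}$ for primitive forms $g'$ of weight $j+2$ in the same way, and we put $\rho_g=1\oplus\chi_p^{j+1}$.

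\begin{lemma}\label{lem.H}
If $\lambda_F\equiv\lambda_f\bmod\varpi$, then {\rm(H)} holds for all $\ell$, including $\ell=p$.
\end{lemma}
\begin{proof}
Since $p>4$, the theorems of Chebotarev and Brauer-Nesbitt give $\bar\rho_F=\bar\rho_f\oplus\bar\chi_p^{k-2}\oplus\bar\chi_p^{k+j-1}$. This proves (H) for $\ell\ne p$. The Hodge-Tate weights lie in $[0,p-2]$, and in this range the Fontaine-Laffaille functor is exact and fully faithful, with image closed under subquotients \cite{FL82}. So the characteristic polynomial of the crystalline Frobenius modulo $\varpi$ depends only on the semisimplified reduction. This proves (H) for $\ell=p$.
\end{proof}

The next lemma bounds the congruences between $\lambda_f$ and the endoscopic lifts.

\begin{lemma}\label{lem.endoscopic}
There is $h_0\in\TT$ such that $\lambda_f(h_0)=\zeta(-1-j)$ and $\lambda_{f',g'}(h_0)=0$ for all cuspidal $f'$ and $g'$.
\end{lemma}
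\begin{proof}
Consider the cuspidal pairs $(f',g')$ together with the pair $(f,g)$. The image of $\TT$ in $\prod\OO$ under their characters is a product of local rings. Let $B$ be the factor through which $\lambda_f$ passes. It suffices to find $h_0$ in $B$, so we keep only the pairs with $\lambda_{f',g'}\equiv\lambda_f \bmod\varpi$. For these,
\[\bar\rho_{f'}\oplus\bar\chi_p^{\kappa}\bar\rho_{g'}=\bar\rho_f\oplus\bar\chi_p^{\kappa}\oplus\bar\chi_p^{k+j-1}.\]
We have $0<\kappa<k+j-1<w-1\le p-2$. By Theorem \ref{th.galois}, neither of the last two characters occurs in $\bar\rho_f$ or in $\bar\rho_{f'}$. Hence $\bar\rho_{f'}=\bar\rho_f$ and $\bar\rho_{g'}=\bar\rho_g$. Moreover, there is $x\in\OO[G_\QQ]$ which acts as $0$ on $\bar\rho_f$ and as $1$ on $\bar\chi_p^\kappa\bar\rho_g$. In each $\rho_{f'}\oplus\chi_p^\kappa\rho_{g'}$, the powers $x^{p^n}$ converge to the projection onto the second summand. By the Chebotarev density theorem, the family of traces of any element of $\OO[G_\QQ]$ lies in $B$. Taking the limit of the traces of $x^{p^n}\mathrm{Frob}_\ell$, we see that $B$ contains the family $(a(\ell,g'))_{(f',g')}$ for every $\ell\ne p$.

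It remains to find a polynomial over $\OO$ in the $T_\ell$, $\ell\ne p$, which kills $S_{j+2}(\SL_2(\ZZ))$ and has eigenvalue $\zeta(-1-j)$ on $g$. Since $0<j+2<p-1$, the operator $q\,d/dq$ is injective on modular forms of weight $j+2$ over $\FF$. Thus a form of this weight over $\OO/\varpi^r$ vanishes if its coefficients of index prime to $p$ vanish. In particular, the algebra generated by these $T_\ell$ on cusp forms is dual to the lattice of integral cusp forms. Let $\OO/\varpi^r$ be its quotient by the elements $T_\ell-g_\ell$. By duality, there is a cusp form whose $n$-th coefficient is congruent to $g_n$ modulo $\varpi^r$ whenever $p\nmid n$. It is then congruent to $g$, so $\varpi^r$ divides $\zeta(-1-j)$. This gives the required polynomial.
\end{proof}

\section{Main results}

We recall that $k\ge3$, that $j\ge2$ is even, and that $p>w=2k+j-2$. Nothing else is assumed.

\begin{theorem}\label{th.ideal}
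If $h\in\TT$ annihilates $S_{(k+j,k)}(\SP_2(\ZZ))$, then $\lambda_f(h)\in\bL(k+j,f)\OO$. Equivalently, $\TT_{k,j}/I_f\cong\OO/\mathfrak a$ with $\mathfrak a\subset\bL(k+j,f)\OO$.
\end{theorem}

\begin{theorem}\label{th.harder}
Suppose that one of the following holds:
\begin{itemize}
\item[(1)] $\frkp$ divides $\bL(k+j,f)$;
\item[(2)] $\frkp$ divides $\bL(k+j,f)/\bL(s,f)$ for some $s\equiv k\bmod2$ with $2\le s\le w-2$ and $L(s,f)\ne0$.
\end{itemize}
Then there are a Hecke eigenform $F\in S_{(k+j,k)}(\SP_2(\ZZ))$ and a prime $\frkp'\mid\frkp$ such that {\rm(H)} holds for every prime number $\ell$.
\end{theorem}

Condition (2) does not involve the periods. Taking $s=k+j/2$ or $s=k+j/2+1$, with $j\ge4$, we obtain \cite[Conjecture 5.2]{HCII}. In the manner of \cite{BKK14}, Theorem \ref{th.ideal} also bounds the depths of the individual congruences.

\begin{corollary}\label{cor.depth}
Let $\lambda_1,\dots,\lambda_d$ be the distinct characters of $\TT$ on $S_{(k+j,k)}(\SP_2(\ZZ))$, and put $m_i=\min_{\ell\ne p}\ord\bigl(\lambda_i(T(\ell))-\lambda_f(T(\ell))\bigr)$. Then
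\[m_1+\dots+m_d\ge\ord\bL(k+j,f).\]
In particular, if only one $\lambda_i$ is congruent to $\lambda_f$, then this congruence holds modulo $\bL(k+j,f)$.
\end{corollary}

These results are deduced from a statement on denominators. Let $\delta$ be the one of $\delta^+,\delta^-$ which lies in the target of $\partial$.

\begin{theorem}\label{th.denominator}
There is a class $e_f\in H^1(\cX,\cE)\otimes K$ on which $\TT$ acts by $\lambda_f$ and for which $\partial e_f=\delta$. If $\alpha\in K$ and $\alpha e_f$ lies in the image of $H^1(\cX,\cE)$, then
\[\alpha\in\zeta(-1-j)\bL(k+j,f)\OO.\]
\end{theorem}

\begin{remark}
Let $k$ be even and $j\equiv0\bmod4$. By \cite[Theorem 5.3]{HCII}, the congruence (H) implies that the lift of $F$ of type $\mathcal A^{(I)}$ and the Klingen-Eisenstein lift of the Saito-Kurokawa lift of $f$ have congruent standard Euler factors at all $\ell\ne p$. So this congruence in degree four also holds without (C.3)--(C.8). The relation $\equiv_{\rm ev}$ of \cite{HCII} involves every rational Hecke operator which preserves integral Fourier coefficients. We do not prove that stronger relation.
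\end{remark}

\section{Modular forms with prescribed poles}

Let $\cH\subset\cX$ be the closure of the locus of products of elliptic curves. It is the smooth divisor $[(\Mbar_{1,1}\times\Mbar_{1,1})/S_2]$, with local equation $z=0$ and normal bundle $\omega^{-1}\boxtimes\omega^{-1}$. For a section of $\cE(\cH)$, the coefficient of $u_1^au_2^{w-2-a}$ in the residue has weight $(3-k+a,\,k+j-1-a)$ in $(\tau,\tau')$. For $a=\kappa-1$ this weight is $(0,j+2)$. Hence the polar part along $z=0$ of
\begin{equation}\label{eq.polar}
\frac12\cdot\frac{\e(z)+1}{\e(z)-1}\Bigl(g(\tau')u_1^{\kappa-1}u_2^{\kappa+j+1}+(-1)^kg(\tau)u_1^{\kappa+j+1}u_2^{\kappa-1}\Bigr)
\end{equation}
is a section $\mathcal P\in H^0(\cX,\cE(\cH)/\cE)$. We denote by $\frkc\in H^1(\cX,\cE)$ its image under the connecting map.

\begin{lemma}\label{lem.boundary-value}
The $f$-component of $\partial\frkc$ is $\beta_f\delta$, where
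\[\beta_f\sim\zeta(-1-j)\bL(k+j,f)\frac{\Omega_+\Omega_-}{(f,f)}\neq0.\]
\end{lemma}
\begin{proof}
On the tree of projective lines covering $\cF$, the line belonging to the diagonal wall has coordinate $\e(z)$. It meets $\cH$ only at $\e(z)=1$, where the residue of $\mathcal P$ is
\[P_0=g_0\bigl(u_1^{\kappa-1}u_2^{\kappa+j+1}+(-1)^ku_1^{\kappa+j+1}u_2^{\kappa-1}\bigr).\]
The values at $0$ and $\infty$ of a rational function with this polar part differ by $\pm P_0$. So $\partial\frkc$ is represented by the cocycle which adds the translates of $\pm P_0$ over the walls separating a fixed chamber from its image. This is, up to a unit, the Poincar\'e dual of the geodesic from $0$ to $\infty$ with coefficient $P_0$. Let $\epsilon=(-1)^k$. The two monomials in $P_0$ contribute equally, and
\[\partial\frkc\cup\varphi^\epsilon\sim g_0\,\varphi^\epsilon(0,\infty)(u_1^{\kappa-1}u_2^{\kappa+j+1})\sim\zeta(-1-j)\bL(\kappa,f).\]
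By the functional equation $\bL(\kappa,f)\sim\bL(k+j,f)$, and this is non-zero since $k+j>(w+1)/2$. The left side equals $\beta_f\,\delta\cup\delta^\epsilon$. The cup product is alternating, so $\delta=\delta^{-\epsilon}$, and the lemma follows from \eqref{eq.cup}.
\end{proof}

We next set up Fourier expansions of meromorphic forms over $\OO$ or $\OO/\varpi^r$. For $Y>0$, let $\cR_Y$ be the ring of formal series $\sum a(T)q^T$, over rational $T$ of bounded denominator, such that $\|T\|\le C(\langle T,Y\rangle+C)$ on the support for some $C>0$. It contains the expansions of all holomorphic forms. An element of $\cR_Y$ also belongs to $\cR_{Y'}$ for $Y'$ near $Y$. It is a unit if $\langle T,Y\rangle$ attains its minimum on the support at a single $T$, and $a(T)$ is a unit. We call $Y$ \emph{generic} if $\langle T,Y\rangle\neq0$ for all rational $T\ne0$.

Let $\chi_{10}$ and $\chi_{12}$ be Igusa's integral cusp forms \cite{Ig79}. Their coefficients of $\e(\tau+\tau')$ are $\e(z)-2+\e(-z)$ and $\e(z)+10+\e(-z)$, and the divisor of $\chi_{10}$ on $\cA$ is $2\cH$. The criterion above gives the following facts.
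\begin{itemize}
\item[(U1)] If $Y$ lies in a chamber, then $\chi_{10}$ is a unit in $\cR_Y$. (The minimum is attained at a single form, equivalent to $u_1^2+u_1u_2+u_2^2$.)
\item[(U2)] If $Y$ is diagonal, then $\chi_{12}-\chi_{10}$ and $\chi_{10}/(\e(z)-1)^2$ are units in $\cR_Y$.
\end{itemize}
Let $\Phi$ be the quotient of a holomorphic form by a product of Hecke translates of $\chi_{10}$. By (U1), $\Phi$ has an expansion $\Phi_Y$ over $\cR_Y$ for every generic $Y$. It changes only when $Y$ crosses one of the corresponding translates of the walls.

We now write down explicit series with the poles \eqref{eq.polar}. For linear forms $\xi=\alpha u_1+\beta u_2$ and $\eta=\alpha'u_1+\beta'u_2$ and a vector $v={}^t(v_1,v_2)$, put
\[\xi\wedge\eta=\alpha\beta'-\alpha'\beta,\qquad v^*=v_2u_1-v_1u_2,\qquad\varepsilon=\tfrac12\bigl(\sgn(\xi\wedge\eta)-\sgn\langle v^*\xi,Y\rangle\bigr),\]
with $\sgn 0=0$. For $n\ge1$, $T\ne0$ and generic $Y$ we define
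\begin{equation}\label{eq.An}
A_n(T,Y)=\sum_{\substack{(\xi,\eta,v)/\pm1\\ \xi\eta=T,\ \xi(v)=n}}\varepsilon\,g_{\eta(v)}\,(v^*)^{\kappa-1}\xi^{\kappa+j+1}\in V_\OO,
\end{equation}
where $\xi,\eta,v$ have coefficients in $\ZZ$. We have $nT=\eta(v)\xi^2-(\xi\wedge\eta)v^*\xi$. Hence every non-zero term satisfies
\begin{equation}\label{eq.positive}
n\langle T,Y\rangle\ge\eta(v)\langle\xi^2,Y\rangle\ge0,
\end{equation}
and the sum is finite if $\det T\ne0$. If $T$ has rank one, then for fixed $\xi,\eta$ the vector $v$ runs over two one-sided arithmetic progressions, on each of which $\varepsilon$ and $\eta(v)$ are constant. We sum over them by the Hurwitz rule
\[\sum_{i\ge0}(a+ib)^{\kappa-1}=-b^{\kappa-1}B_\kappa(a/b)/\kappa,\]
where $B_\kappa$ is the Bernoulli polynomial. Here $b$ is a primitive linear form dividing $\xi$, so the result lies in $V_\OO$. The rule is homogeneous, and it is compatible with removing initial terms and with splitting a progression into subprogressions. The $A_n$ obey the same $\GL_2(\ZZ)$-equivariance as Fourier coefficients of weight $(k+j,4-k)$, with $Y$ transformed contragrediently to $T$.

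The coefficient $A_1(T,Y)$ depends only on the chamber of $Y$. The terms which change across the diagonal wall are those with $(\xi,v)=(u_2,{}^t(0,1))$ or $(u_1,{}^t(1,0))$. On each side of the wall, their sum is exactly the non-constant part of the expansion of \eqref{eq.polar}. Since the dual graph is a tree, we can choose $A_1(0,Y)$ on the chambers so that its jumps are those of the constant term of \eqref{eq.polar} and of its $\GL_2(\ZZ)$-translates. We put
\[\Phi^0_Y=\sum_TA_1(T,Y)q^T.\]
As \eqref{eq.positive} holds throughout a chamber, this series lies in $\cR_Y\otimes V_\OO$.

\begin{lemma}\label{lem.hecke}
Let $n$ be square-free and prime to $p$. For $T\ne0$, the $T$-th coefficient of $(\Phi^0|U_n)_Y$ is $A_n(T,Y)$.
\end{lemma}
\begin{proof}
Let $\ell\nmid np$. By induction, it suffices to show that \eqref{eq.hecke} transforms $A_n$ into $A_{n\ell}+\ell^\kappa g_\ell A_n$. The $\Lambda$-term of \eqref{eq.hecke} is the sum \eqref{eq.An} formed with the lattice $\Lambda$ in place of $\ZZ^2$, and with $v^*/\ell$ in place of $v^*$.

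Fix $T$. Every triple which occurs arises, on multiplying its entries by powers of $\ell$, from a unique triple $(\xi,\eta,v)$ over $\ZZ[1/\ell]$ with $\xi\eta=T$, $\xi(v)=n$ and $v\in\ZZ^2\setminus\ell\ZZ^2$. This scaling does not alter $\varepsilon$. Let $-s$ and $s'$ be the $\ell$-adic valuations of $\xi$ and $\eta$, so that $0\le s\le s'$. Put $t=\eta(v)$, $x=\ell^{\kappa-1}g_{\ell t}$ and $y=\ell^{\kappa+j+1}g_{t/\ell}$. The contributions are the following multiples of $\varepsilon(v^*)^{\kappa-1}\xi^{\kappa+j+1}$.
\[
\begin{array}{l|l|l|l}
\text{term}&\text{triple}&\text{condition}&\text{multiple}\\ \hline
\ell^\kappa A_n(\ell T)&(\xi,\ell\eta,v)&s=0&\ell x\\
\Lambda=\ZZ v+\ell\ZZ^2&(\xi,\eta/\ell,v)&s\le1&y\\
\Lambda=\ker(\xi\bmod\ell)&(\xi/\ell,\eta,\ell v)&s=0&x\\
\ell^{\kappa+j+1}A_n(T/\ell)&(\xi,\eta/\ell,v)&s=0,\ s'\ge1&y\\ \hline
A_{n\ell}(T)&(\xi,\eta,\ell v)&s=0&x\\
A_{n\ell}(T)&(\ell\xi,\eta/\ell,v)&s\le1,\ s'\ge1&y\\
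\ell^\kappa g_\ell A_n(T)&(\xi,\eta,v)&s=0&\ell x+y
\end{array}
\]
The last line uses $g_\ell g_t=g_{\ell t}+\ell^{j+1}g_{t/\ell}$. For each $(s,s')$, the first four lines and the last three have the same sum. For $T$ of rank one the same comparison applies, by the stated properties of the Hurwitz rule.
\end{proof}

\begin{lemma}\label{lem.local}
Let $Y_0>0$. There are $F_0\in\{\chi_{10},\chi_{12}-\chi_{10}\}$ and a section $\Xi$ of $\cE(\cH)$ over $\{F_0\neq0\}\subset\cA$ with polar part $\mathcal P$, such that $F_0$ is a unit in $\cR_{Y_0}$ and $\Xi_Y-\Phi^0_Y$ is the same for all generic $Y$ near $Y_0$.
\end{lemma}
\begin{proof}
If $Y_0$ lies in a chamber, take $F_0=\chi_{10}$ and $\Xi=0$. Otherwise we may assume that $Y_0$ is diagonal, and we take $F_0=\chi_{12}-\chi_{10}$. The locus $F_0\ne0$ has an affine coarse space, so $\mathcal P$ lifts to a section $\Xi=G_0/(\chi_{10}F_0^e)$ with $G_0$ holomorphic. Subtract from $G_0$ the product of $\chi_{10}F_0^e$ and \eqref{eq.polar}. In the difference, each coefficient of $\e(a\tau+a'\tau')$ is a Laurent polynomial in $\e(z)$ divisible by $(\e(z)-1)^2$. By (U2), $\Xi$ minus \eqref{eq.polar} therefore lies in $\cR_{Y_0}\otimes V_\OO$. So $\Xi$ has the same jump across the wall as \eqref{eq.polar}, which is the jump of $\Phi^0$.
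\end{proof}

\begin{proposition}\label{prop.coefficients}
Let $(b_n)$ be a finite family in $\OO$, indexed by square-free $n$ prime to $p$, such that $\sum b_nU_n\frkc\in\varpi^rH^1(\cX,\cE)$. Then there is a meromorphic form $\Phi$ of weight $(k+j,4-k)$ over $\OO/\varpi^r$, with denominator a product of Hecke translates of $\chi_{10}$, such that for $T\neq0$ the $T$-th coefficient of $\Phi_Y$ is
\[\sum_nb_nA_n(T,Y)+B(T).\]
Here $B(T)$ is independent of $Y$, and it vanishes unless $T\ge0$. Moreover, there is a constant $B_0$ such that $B(\xi^2)=B_0\,\xi^{w-2}$ for all primitive $\xi$.
\end{proposition}
\begin{proof}
Put $U=\sum b_nU_n$. Write $U=\sum_Mb_M[M]$ with $b_M\in\OO$, where $M$ runs over triangular representatives of the cosets in finitely many double cosets, and put $\Psi=\prod_M\chi_{10}|M$. This is a form of level one, non-zero modulo $\varpi$. The Hecke correspondences on $\cA$ are finite \'etale, and pullback and trace commute with connecting maps. Hence $U\frkc|_\cA$ is the image of the polar part $U\mathcal P\in H^0(\cA,\Psi^{-1}\cE/\cE)$. This class vanishes modulo $\varpi^r$. So there is a section $\Phi$ of $\Psi^{-1}\cE$ over $\OO/\varpi^r$ with polar part $U\mathcal P$.

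We claim that $\Phi_Y-(\Phi^0|U)_Y$ does not depend on $Y$. Fix $Y_0$. For each $M$, apply Lemma \ref{lem.local} to the transform of $Y_0$ by $M$, obtaining $F_M$ and $\Xi_M$. Pass to a principal level, prime to $p$, on which all the maps $M$ are defined. There $\Phi-\sum b_M\Xi_M|M$ is regular wherever $\prod F_M|M$ is non-zero. Its product with a power of $\prod F_M|M$ is thus a holomorphic form. Since $\prod F_M|M$ is a unit in $\cR_{Y_0}$, the expansion of $\Phi-\sum b_M\Xi_M|M$ is constant near $Y_0$. So is $\sum b_M((\Xi_M-\Phi^0)|M)_Y$, by Lemma \ref{lem.local}. The cone is connected, and the claim follows.

Let $B(T)$ be the coefficients of this difference. Lemma \ref{lem.hecke} gives the stated formula, and shows that $B(T)$ is $\GL_2(\ZZ)$-equivariant for $T\ne0$. If $T$ is not positive semi-definite, then $\langle T[A],Y\rangle$ is unbounded below for $A\in\GL_2(\ZZ)$. As the difference has components in $\cR_Y$, we get $B(T)=0$. Finally, $B(\xi^2)$ is invariant under the unipotent stabilizer of $\xi$. Since $p>w$, it is a multiple of $\xi^{w-2}$. The multiplier is independent of $\xi$, because $\SL_2(\ZZ)$ acts transitively on primitive linear forms.
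\end{proof}

\section{An Eisenstein series of half-integral weight}

We fix $\chi$ as in Proposition \ref{prop.nonvanishing}, and put $N=3^\nu$ and $m=N^2$. The theta series $\theta_{m,r}(\tau,z)=\sum_{x\equiv r\,(2m)}\e(x^2\tau/4m+xz)$, for $r$ modulo $2m$, transform with weight $1/2$ under the Weil representation $\rho_m$ (cf. \cite[\S5]{EZ85}). For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $c>0$, Poisson summation gives
\begin{equation}\label{eq.weil}
\rho_m(\gamma)_{r',r}=(2mci)^{-1/2}\sum_{\substack{x\bmod 2mc\\x\equiv r'\,(2m)}}\e\Bigl(\frac{ax^2-2xr+dr^2}{4mc}\Bigr).
\end{equation}

\begin{lemma}\label{lem.cohen}
There is a holomorphic modular form $C=(C_r)$ of weight $\kappa+1/2$ for $\rho_m$,
\[C_r(\tau)=\sum_{D\ge0,\ D\equiv r^2\,(4m)}c(D,r)\e(D\tau/4m),\]
with the following properties.
\begin{itemize}
\item[(1)] All $c(D,r)$ are integral, $c(D,-r)=(-1)^\kappa c(D,r)$, and $c(0,2Nx)=c_0\chi(x)$ with a constant $c_0$.
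\item[(2)] If $3\mid r$, then $\sum_{i\bmod3}c(D,r+2im/3)=0$.
\item[(3)] $\zeta(s-\kappa+1)\sum_{r\ge1}c(r^2,r)r^{-s}=L(1-\kappa,\bar\chi)L(s,\chi)L(s-2\kappa+1,\bar\chi)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\mathfrak v$ be the vector whose component at $r=2Nx$ is $\chi(x)$ and whose other components vanish. We take
\[C=c_0\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\ZZ)}(c\tau+d)^{-\kappa-1/2}\rho_m(\gamma)^{-1}\mathfrak v,\]
with $c_0$ to be chosen. For $\kappa=1$ we use Hecke summation. The identity $\theta_{m/9,r'}(\tau,3z)=\sum_{r\equiv3r'\,(2m/3)}\theta_{m,r}(\tau,z)$ shows that the sums in (2) define an intertwining map from $\rho_m$ to $\rho_{m/9}$. This map kills $\mathfrak v$, because $\chi$ is primitive. This proves (2).

Let $D=r^2-4mn$ and $Q(x)=Nx^2-rx+Nn$. By \eqref{eq.weil} and the Lipschitz formula, for $D>0$ we have $c(D,r)=u_0c_0\pi^\kappa D^{\kappa-1/2}Z(\kappa)$, where $u_0$ is a unit independent of $(D,r)$ and
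\[Z(s)=\sum_{c\ge1}c^{-s-1}\sum_{ad\equiv1\,(c)}\ \sum_{x\bmod Nc}\chi(x)\,\e\Bigl(\frac{rx}{Nc}-\frac{ax^2+dn}c\Bigr).\]
Choose $d$ prime to $Nc$, replace $x$ by $dx$, and average over the choices. With Euler's function $\phi$, the inner double sum becomes
\[\frac{\phi(c)}{\phi(Nc)}\sum_{x\bmod Nc}\chi(x)\sum_{d\in(\ZZ/Nc)^\times}\chi(d)\,\e\Bigl(\frac{-dQ(x)}{Nc}\Bigr).\]
By \cite[Lemma 3.1.3]{Mi89}, the sum over $d$ is a fixed unit times
\[\sum_{e\mid(c,Q(x))}e\,\mu(c/e)\chi(c/e)\bar\chi(Q(x)/e).\]
Hence, up to a fixed unit,
\[Z(s)=\frac{W(s)}{L(s,\chi)}\sum_{e\ge1}\frac{\chi(e)\,\#\{x\bmod e: Q(x)\equiv0\}}{e^{s}}=\frac{W(s)L_D(s,\chi)}{L(2s,\chi^2)},\]
where the factor at $3$ is
\[W(s)=\sum_{i\ge0}3^{-is}\frac{\phi(3^i)}{\phi(3^iN)}\sum_{\substack{x\bmod3^iN\\3^i\mid Q(x)}}\chi(x)\bar\chi(Q(x)/3^i).\]
The second expression for $Z(s)$ is \cite[Proposition 3]{Za77}, twisted by $\chi$. In it, $L_0(s,\chi)=L(2s-1,\chi^2)$, and for $D=D_0t^2$ with $D_0$ a fundamental discriminant or $1$,
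\[L_D(s,\chi)=L(s,\chi\chi_{D_0})\sum_{de\mid t}\mu(d)\chi\chi_{D_0}(d)d^{-s}\chi^2(e)e^{1-2s}.\]

If $D\neq0$, the terms of $W$ with $i$ large vanish. Indeed, near a simple $3$-adic root of $Q$ the value $\chi(x)$ is constant, while $Q(x)/3^i$ is equidistributed modulo $N$. So $W(\kappa)$ is integral. If $D=0$, then $W(s)$ converges for $\mathrm{Re}\,s>1/2$. The characters $\chi^2$ and $\chi\chi_{D_0}$ are non-trivial, so $Z(s)$ is holomorphic at $s=1$ for every $D$. For $D\le0$ the archimedean factor in the Hecke summation vanishes at the point of evaluation. Hence for $\kappa=1$, too, $C$ is holomorphic with constant term $c_0\mathfrak v$.

By the functional equations, $L(2\kappa,\chi^2)\sim\pi^{2\kappa}L(1-2\kappa,\bar\chi^2)$ and
\[D_0^{\kappa-1/2}L(\kappa,\chi\chi_{D_0})\sim\pi^\kappa L(1-\kappa,\bar\chi\chi_{D_0})\qquad(D_0>0).\]
These values at non-positive integers are integral, because the conductors are not powers of $p$. For $D=r=1$ we have $W=\chi(-1)$. We may therefore choose $c_0\sim L(1-2\kappa,\bar\chi^2)$ so that $c(1,1)=L(1-\kappa,\bar\chi)$. Since $t^{2\kappa-1}d^{-\kappa}e^{1-2\kappa}\in\ZZ$ for $de\mid t$, all $c(D,r)$ are integral. This proves (1).

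For (3), take $n=0$. The summand of $W$ is then $\bar\chi((Nx-r)/3^i)$, with $3\nmid x$. For $i\ge2$, the shifts of $x$ by multiples of $3^{i-1}$ change the argument by multiples of $N/3$, so the $i$-th term vanishes. From $i=0,1$ we find that $W(\kappa)$ equals $\bar\chi(-r)$ if $3\nmid r$, equals $-3^{-\kappa}\bar\chi(-r/3)$ if $3\,\|\,r$, and vanishes if $9\mid r$. Inserting the formula for $L_{r^2}(\kappa,\chi)$, we get
\[\sum_{r\ge1}\frac{c(r^2,r)}{r^s}=c(1,1)(1-3^{\kappa-1-s})L(s-2\kappa+1,\bar\chi)L(s,\chi)\sum_{3\nmid d}\mu(d)d^{\kappa-1-s}.\]
This is (3).
\end{proof}

We need the Shimura lift of $C$ at all cusps. The following is \cite[Theorem 14.3]{Bo98} for holomorphic input in signature $(2,1)$. The constant terms will play no role.

\begin{theorem}\label{th.borcherds}
Let $(L,Q)$ be an even lattice of signature $(2,1)$ with bilinear form $(\ ,\ )$, and let $\kappa\ge1$. Consider a holomorphic modular form of weight $\kappa+1/2$ for the Weil representation of $L$. For $X\in L^\vee$, let $c(X)$ be its coefficient of index $(X+L,Q(X))$. Its theta lift is a holomorphic function $\Theta$ on $\{Z\in L\otimes\CC: Q(Z)=0,\ (Z,\bar Z)>0\}$, homogeneous of degree $-\kappa$ and compatible with isometries. If $\iota\in L$ is primitive and isotropic and $(Z,\iota)=1$, then
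\[\Theta(Z)=\mathrm{const}+\sum_X\sum_{d\ge1}d^{\kappa-1}c(X)\e(d(X,Z)),\]
where $X$ runs over the elements of $(L^\vee\cap\iota^\perp)/\ZZ\iota$ with $\mathrm{Im}(X,Z)>0$.
\end{theorem}

With $\xi=\alpha u_1+\beta u_2$ and $\eta=\alpha'u_1+\beta'u_2$ as before, we define for $n\geq 1$
\begin{equation}\label{eq.S}
S(n)=\sum_{\substack{\beta\beta'=m\\ \beta>0}}\beta^{\kappa+j+1}\sum_{\substack{(\alpha,\alpha')\in\ZZ^2/\ZZ(\beta,\beta')\\ \xi\wedge\eta>0}}c\bigl((\xi\wedge\eta)^2,\alpha\beta'+\alpha'\beta\bigr)\sum_{\substack{\xi(v)=n\\v_1>0}}v_1^{\kappa-1}g_{\eta(v)}.
\end{equation}
The sum is finite, since $n\beta'=\eta(v)\beta+(\xi\wedge\eta)v_1$.

\begin{proposition}\label{prop.G}
There are $G\in M_w(\SL_2(\ZZ))$ and a function $\vartheta$ on $\ZZ/N\ZZ$ such that $(G,f)\sim\Omega_+\Omega_-$ and
\[a(n,G)=S(n)+\vartheta(n)g_n\qquad\text{for all $n\ge1$ prime to $3$}.\]
\end{proposition}
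\begin{proof}
Give $M_2(\ZZ)$ the unimodular form $Q=-\det$. For a primitive $B$ of determinant $m$, the lattice $B^\perp$ has signature $(2,1)$, and its dual is the orthogonal projection of $M_2(\ZZ)$. The map $X\mapsto-(X,B)$ identifies its discriminant form with $(\ZZ/2m\ZZ,\,r^2/4m)$. So $C$ has a lift $\Theta_B$. Put
\[F_B(\tau)=\Theta_B\Bigl(B\left(\begin{smallmatrix}\tau&-\tau^2\\1&-\tau\end{smallmatrix}\right)\Bigr).\]
The isometries $X\mapsto\gamma'X\gamma$ show that $F_{\gamma'B\gamma}=F_B|_{2\kappa}\gamma$ for $\gamma,\gamma'\in\SL_2(\ZZ)$. Let $J(B,\tau)$ be the usual automorphy factor. Then
\[G=m^{\kappa+j+1}\sum_BF_B(\tau)J(B,\tau)^{-j-2}g(B\tau),\]
summed over primitive $B$ modulo $\SL_2(\ZZ)$ on the left, has weight $w$ and level one.

Take $B=\left(\begin{smallmatrix}\beta&b\\0&\beta'\end{smallmatrix}\right)$ with $b$ modulo $\beta'$. Apply Theorem \ref{th.borcherds} with $\iota=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$, the vectors $X$ being the projections of $\mathrm{diag}(\alpha,\alpha')$. We get
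\[\beta'^{\,\kappa}F_B(\tau)=\mathrm{const}+\sum_{(\alpha,\alpha')}\sum_{d\ge1}d^{\kappa-1}c\bigl((\xi\wedge\eta)^2,\alpha\beta'+\alpha'\beta\bigr)\e\bigl(d(\alpha\tau-\alpha'B\tau)\bigr),\]
with $(\alpha,\alpha')$ as in \eqref{eq.S}. If $B$ is not primitive, this double sum vanishes: shift $(\alpha,\alpha')$ by multiples of $(\beta,\beta')/3$ and use Lemma \ref{lem.cohen} (2). So we may sum it over all $b$. After multiplication by $g_t\e(tB\tau)$, the sum over $b$ gives a factor $\beta'$ and the condition $t=\alpha'd+\beta'v_2$ with $v_2\in\ZZ$. The exponent of $\e(\tau)$ is then $\alpha d+\beta v_2$. With $v_1=d$, the total contribution to $a(n,G)$ is $S(n)$. For $3\nmid n$, the constant term of $F_B$ contributes only if $\beta\mid\beta'$. In that case $\beta\mid N$, and the contribution is a constant times $g_n\e(nb/\beta)$. This proves the formula for $a(n,G)$.

Let $E_\chi\in M_{2\kappa}(\Gamma_0(m))$ be the Eisenstein series with $L$-function $L(s,\chi)L(s-2\kappa+1,\bar\chi)$. By Lemma \ref{lem.cohen} (3), $F_B=L(1-\kappa,\bar\chi)E_\chi$ for $B=\mathrm{diag}(m,1)$. Thus $G$ is a unit times the trace of $E_\chi(\tau)g(m\tau)$ from $\Gamma_0(m)$ to $\SL_2(\ZZ)$. The trace of $E_\chi$ to $\Gamma_0(m/3)$ vanishes, since no form of that level has the same Hecke eigenvalues away from $3$. So we may replace $g(m\tau)$ by
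\[g(m\tau)-3^{-j-2}g(m\tau/3)=\frac{(j+1)!}{(2\pi i)^{j+2}}\,\zeta^{(3)}(j+2)\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(m)}J(\gamma,\tau)^{-j-2},\]
where $\zeta^{(3)}(s)=(1-3^{-s})\zeta(s)$. We apply the Rankin-Selberg method \cite[\S2 and Lemma 1]{Sh76} at $s=w-1$ to
\[\sum_n a(n,f)a(n,E_\chi)n^{-s}=\frac{L(s,f,\chi)L(s-2\kappa+1,f,\bar\chi)}{\zeta^{(3)}(2s-w-2\kappa+2)}.\]
The factor $\zeta^{(3)}(j+2)$ cancels, and we obtain
\[(G,f)\sim\pi^{-(w-1)}L(w-1,f,\chi)\cdot\pi^{-(j+2)}L(j+2,f,\bar\chi).\]
These two values belong to periods of opposite signs. By the choice of $\chi$, the product is a unit times $\Omega_+\Omega_-$.
\end{proof}

\section{Proof of Theorem \ref{th.denominator}}

\begin{proposition}\label{prop.key}
Let $(b_n)$ be a finite family in $\OO$, indexed by square-free $n$ prime to $3p$, such that
\begin{equation}\label{eq.orth}
\sum_nb_n\vartheta(n)g_n=0\quad\text{for every function $\vartheta$ on $\ZZ/N\ZZ$}.
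\end{equation}
If $\sum b_nU_n\frkc\in\varpi^eH^1(\cX,\cE)$, then $\sum b_na(n,G)\equiv0\bmod\varpi^e$.
\end{proposition}
\begin{proof}
Let $\Phi$ be as in Proposition \ref{prop.coefficients}, and evaluate it at $u={}^t(0,1)$. Let $\phi_m(\tau,z)$ be the coefficient of $\e(m\tau')$. It is a meromorphic Jacobi form of weight $2-\kappa$ and index $m$ over $\OO/\varpi^e$. More precisely, it is a section of the Jacobi line bundle on the universal elliptic curve over $\mathcal M_{1,1}$, regular outside the torsion points of some order prime to $p$. Indeed, the first Fourier-Jacobi coefficient of $\chi_{10}$ vanishes only along the zero section.

We first compute its expansion. Take a generic $Y=\left(\begin{smallmatrix}1&\lambda\\ \lambda&y\end{smallmatrix}\right)$ with $y$ large. For fixed $\lambda$, the series $\Phi_Y$ does not depend on such $y$. Its terms with $T=n_0u_1^2+ru_1u_2+mu_2^2$ give the expansion $\sum a(n_0,r)\e(n_0\tau+rz)$ of $\phi_m$ along $\mathrm{Im}\,z=\lambda\,\mathrm{Im}\,\tau$. In \eqref{eq.An} we normalize $\beta>0$. Then $\beta\beta'=m$, and $(v^*)^{\kappa-1}\xi^{\kappa+j+1}$ takes the value $(-v_1)^{\kappa-1}\beta^{\kappa+j+1}$. For $v_1\neq0$ we have
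\[\varepsilon=\tfrac12\bigl(\sgn(\xi\wedge\eta)+\sgn v_1\bigr),\]
which is independent of $\lambda$. A term with $v_1=0$ vanishes unless $\kappa=1$. In that case $\beta$ divides both $n$ and $m$, so $\beta=1$ and $\eta(v)=nm$. The term is then $g_n$ times a quantity independent of $n$, and it disappears by \eqref{eq.orth}.

Thus $a(n_0,r)$ is independent of $\lambda$. By equivariance, it depends only on $D=r^2-4mn_0$ and on $r$ modulo $2m$. It vanishes for large $D$, for the same reason that \eqref{eq.S} is finite. Hence $\phi_m=\sum_rh_r\theta_{m,r}$ with Laurent series $h_r$, and $\phi_m$ has no pole on the Tate curve. By the $q$-expansion principle, applied to its polar parts along the torsion points, $\phi_m$ has no pole at all.

The direct image of the Jacobi line bundle on $\mathcal M_{1,1}$ is locally free and commutes with base change, and $\mathcal M_{1,1}$ has an affine coarse space. So $\phi_m$ lifts to a weakly holomorphic Jacobi form $\sum\tilde h_r\theta_{m,r}$ with coefficients in $\OO$. Then $\sum_r\tilde h_rC_r$ is a weakly holomorphic modular form of weight $2$ and level one, so its constant term is zero. The coefficients of $C$ are integral, and therefore
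\begin{equation}\label{eq.residue}
\sum_{r\bmod 2m}\ \sum_{n_0\le r^2/4m}a(n_0,r)\,c(r^2-4mn_0,r)\equiv0\mod\varpi^e.
\end{equation}

The terms with $D=0$ and $c(0,r)\ne0$ have $T=\xi^2$, where $\xi=xu_1+Nu_2$ and $3\nmid x$. For these, $\eta=\xi$ and $v_1$ runs over the class of $n/x$ modulo $N$. So the value of $A_n(T,Y)$ is $g_n$ times a function of $n$ modulo $N$, and it disappears by \eqref{eq.orth}. The terms $B(T)$ contribute $c_0B_0N^{w-2}\sum_x\chi(x)=0$.

For $D>0$ we have $B(T)=0$. A factorization $T=\xi\eta$ has $D=(\xi\wedge\eta)^2$ and $r=\alpha\beta'+\alpha'\beta$. Changing the signs of $\alpha,\alpha',v_1$ multiplies both $c(D,r)$ and $\varepsilon(-v_1)^{\kappa-1}$ by $(-1)^\kappa$. So \eqref{eq.residue} reads
\[2(-1)^{\kappa-1}\sum_nb_nS(n)\equiv0\mod\varpi^e.\]
By Proposition \ref{prop.G} and \eqref{eq.orth}, we have $\sum b_nS(n)=\sum b_na(n,G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th.denominator}]
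Consider the finite-dimensional space
\[\bigl(H^1(\cX,\cE)\otimes K\bigr)\oplus M_w(\SL_2(\ZZ))_K\oplus\bigoplus_{\psi\bmod N}K_\psi,\]
where $\psi$ runs over the Dirichlet characters and each $K_\psi$ is a line. For $\ell\nmid3p$, let $U_\ell$ act on the second summand by $T_\ell$ and on $K_\psi$ by $\psi(\ell)g_\ell$. Choose a finite set of primes $\Sigma\supset\{3,p\}$ for which the linear span of the operators $U_\ell$, $\ell\notin\Sigma$, has minimal dimension. Each of them is then a linear combination of operators $U_{\ell'}$ with $\ell'$ outside any given finite set. So the commutative algebra which they generate is spanned by the $U_n$ with $n$ square-free and prime to $\Sigma$. Let
\[\Pi=\sum_nb_nU_n\qquad(b_n\in K)\]
be the idempotent of this algebra belonging to the character $U_\ell\mapsto a(\ell,f)$.

Since $\rho_f$ is irreducible, $\Pi$ kills each $K_\psi$. This gives \eqref{eq.orth}. On $M_w(\SL_2(\ZZ))$, the operator $\Pi$ is the projection onto $f$. By Proposition \ref{prop.G},
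\[\sum_nb_na(n,G)=\frac{(G,f)}{(f,f)}\sim\frac{\Omega_+\Omega_-}{(f,f)}.\]
Since $k+j-1>(w-1)/2$, the bound in Proposition \ref{prop.inner} shows that $\Pi$ kills $H^1_!\otimes K$. By Lemma \ref{lem.boundary} and \eqref{eq.equiv}, $\partial$ therefore embeds $\Pi(H^1(\cX,\cE)\otimes K)$ in the line $K\delta$, and $\TT$ acts on it by $\lambda_f$. By Lemma \ref{lem.boundary-value}, the class $e_f=\beta_f^{-1}\Pi\frkc$ satisfies $\partial e_f=\delta$.

Now let $\alpha e_f$ be the image of $x\in H^1(\cX,\cE)$. For large $e$, the numbers $b_n'=\varpi^e\alpha\beta_f^{-1}b_n$ lie in $\OO$, and the equality $\sum b'_nU_n\frkc=\varpi^ex$ holds in $H^1(\cX,\cE)$ itself. Proposition \ref{prop.key}, applied to $(b'_n)$, gives
\[\alpha\beta_f^{-1}\frac{\Omega_+\Omega_-}{(f,f)}\in\OO.\]
By Lemma \ref{lem.boundary-value}, this says that $\alpha\in\zeta(-1-j)\bL(k+j,f)\OO$.
\end{proof}

\section{Proofs of Theorems \ref{th.ideal} and \ref{th.harder}}

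\begin{proof}[Proof of Theorem \ref{th.ideal}]
A non-zero multiple of $\delta=\partial e_f$ lies in the image of $\partial$. By Lemma \ref{lem.boundary}, there is $x\in H^1(\cX,\cE)$ with $\partial x=\delta$, and then $e_f-x\in H^1_!\otimes K$. Let $h$ annihilate $S_{(k+j,k)}(\SP_2(\ZZ))$, and let $h_0$ be as in Lemma \ref{lem.endoscopic}. By Proposition \ref{prop.inner}, $hh_0$ kills $H^1_!\otimes K$. Hence
\[\zeta(-1-j)\lambda_f(h)\,e_f=hh_0\,e_f=hh_0\,x\]
lies in the image of $H^1(\cX,\cE)$. Theorem \ref{th.denominator} gives $\lambda_f(h)\in\bL(k+j,f)\OO$. The second formulation follows, with $\mathfrak a$ the image under $\lambda_f$ of the annihilator of the cusp forms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.depth}]
Choose a prime $\ell_i$ at which the minimum $m_i$ is attained, and apply Theorem \ref{th.ideal} to $h=\prod_i\bigl(T(\ell_i)-\lambda_i(T(\ell_i))\bigr)$.
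\end{proof}

\begin{proof}[Proof of Theorem \ref{th.harder}]
By \eqref{eq.integral}, condition (2) implies condition (1). Under (1), Corollary \ref{cor.depth} gives an eigenform $F$ with $\lambda_F\equiv\lambda_f\bmod\varpi$. Lemma \ref{lem.H} completes the proof.
\end{proof}

\section{Examples}

(1) Let $(k,j,p)=(10,4,41)$. The space $S_{(14,10)}(\SP_2(\ZZ))$ is spanned by one form $F$, and $41$ divides $\bL(14,f)$. We have $a(2,f)=-288$ and $\lambda_F(T(2))=-1680$ (cf. \cite{Ha08}). Thus $\lambda_f(T(2))-\lambda_F(T(2))=9840=41\cdot240$, and the bound of Theorem \ref{th.ideal} is attained.

\smallskip
(2) We give an example with $\bar\rho_f$ reducible. The irregular indices of $p=157$ are $62$ and $110$. So there are a primitive form $f$ of weight $w=110$ and a prime $\frkp\mid157$ with $a(\ell,f)\equiv1+\ell^{109}\bmod\frkp$ for all $\ell$. We claim that, for even $s$ with $2\le s\le108$,
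\begin{equation}\label{eq.example}
\frkp\mid\bL(s,f)\iff157\mid\zeta(1-s)\zeta(s-109).
\end{equation}

Let $H$ be the part of the parabolic cohomology $H^1_{\rm par}(\SL_2(\ZZ),V_\FF)$ killed by all $T_\ell-1-\ell^{109}$, $\ell\neq p$. By \cite{FJ95}, $H$ is a Fontaine-Laffaille representation with weights $0$ and $109$. The multiplicity of the weight $109$ is the dimension of the corresponding eigenspace of cusp forms over $\FF$. This dimension is one, as $q\,d/dq$ is injective in this weight. By the Eichler-Shimura relation, the constituents of $H$ are $1$ and $\bar\chi_p^{-109}$. So the eigenspace of complex conjugation in $H$ with the sign of the Eisenstein class is a line.

The Eisenstein class is given by a cocycle whose value at $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ is divisible by $\zeta(-109)$. The coefficients of its value at $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ are, up to units, the numbers $\zeta(1-s)\zeta(s-109)$ with $s$ even (cf. \cite{KZ84}). The one with $s=2$ is a unit. Hence the reduction of this class spans the line above, and it is a non-zero multiple of the reduction of $\delta^+$. This proves \eqref{eq.example}.

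Take $(k,j)=(50,12)$, so that $k+j=62$. By \eqref{eq.example} and Theorem \ref{th.harder}, there are a Hecke eigenform $F\in S_{(62,50)}(\SP_2(\ZZ))$ and a prime $\frkp'\mid157$ such that
\[L_\ell(X,F,\mathrm{Sp})\equiv(1-X)(1-\ell^{48}X)(1-\ell^{61}X)(1-\ell^{109}X)\mod\frkp'\]
for all $\ell$. The hypothesis on the Galois image in \cite{HCII} and \cite{KT} fails here.

\smallskip
(3) At primes where $\bar\rho_f$ is reducible, the choice of periods matters. Let $f=\Delta$ and $(k,j,p)=(5,4,691)$. If one makes the even period polynomial of $\Delta$ primitive, then $691$ divides its coefficient at $s=9$ (cf. \cite{KZ84}), although $S_{(9,5)}(\SP_2(\ZZ))=0$. With the periods of Section 3, the value $\bL(9,\Delta)$ is a unit, in agreement with Theorem \ref{th.ideal}.

\appendix
\section{Non-vanishing modulo $\frkp$}

Here we prove Proposition \ref{prop.nonvanishing}. The non-vanishing modulo $\frkp$ of a single twisted value goes back to Ash and Stevens \cite{AS86}, and twists of prime power conductor were studied by Kim and Sun \cite{KS}. We need one character for three values. We combine the trace argument of Washington and Sinnott \cite{Wa78, Si87} with the proof of Ihara's lemma and with a use of primes in progressions familiar from the congruence subgroup problem \cite{Se70}.

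Fix $\FF$ containing the cube roots of unity, and let $3^e$ be the exact power of $3$ dividing $\#\FF^\times$. Put $L=3^{2e}p$ and $n(t)=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$. Let $\varphi$ be the reduction of $\tilde\varphi^+$ or of $\tilde\varphi^-$. Its class in $H^1(\SL_2(\ZZ),V_\FF)$ is non-zero. For $\theta\in\FF$ with $\theta^{3^e}=1$, put
\[\varphi_\theta=\sum_{t\bmod3^e}\theta^t\,\varphi|n(t/3^e).\]
This symbol is invariant under $\Gamma(3^{2e})$.

Suppose that an $\FF$-valued symbol $\psi$ is invariant under a congruence subgroup contained in $\Gamma(p)$. Then $h_\psi(\gamma)=\psi(x,\gamma x)$ is a homomorphism on that subgroup. It is independent of $x$, and it kills unipotent elements. We call $\psi$ \emph{negligible} if $h_\psi$ vanishes on some congruence subgroup. The negligible symbols form a subspace stable under $\GL_2(\ZZ[1/3])$.

\begin{lemma}\label{lem.ihara}
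If $\theta$ has order $3^e$, then $\varphi_\theta$ is not negligible.
\end{lemma}
\begin{proof}
Suppose that it is. An element of $\SL_2(\ZZ)$ congruent to $\mathrm{diag}(a,a^{-1})$ modulo $3^{2e}$ carries $\varphi_\theta$ to $\varphi_{\theta^{a^2}}$, and $\mathrm{diag}(-1,1)$ carries it to $\pm\varphi_{\theta^{-1}}$. So $\varphi_\theta$ is negligible for every $\theta$ of order $3^e$. The remaining $\varphi_\theta$ are fixed by $n(1/3)$, and $3^e\varphi=\sum_\theta\varphi_\theta$. Hence $\varphi|n(1/3)-\varphi$ is negligible.

Let $\Gamma'$ be the conjugate of $\SL_2(\ZZ)$ generated by $n(1/3)$ and ${}^tn(3)$. The symbol $\varphi'=\frac14\sum_{\gamma\in\Gamma_0(3)\backslash\Gamma'}\varphi|\gamma$ is $\Gamma'$-invariant, and $\varphi-\varphi'$ is negligible. By Wohlfahrt's theorem \cite{Wo64}, $\Gamma(M)$ is generated, up to $\pm1$, by its unipotent elements together with any congruence subgroup contained in it. So $h_\varphi=h_{\varphi'}$ on $\Gamma(3p)$. This group has index $6$ in $\Gamma(p)\cap\Gamma'(p)$, so the equality holds on that intersection.

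The principal congruence subgroup of level $p$ in $\SL_2(\ZZ[1/3])$ is the amalgam of $\Gamma(p)$ and $\Gamma'(p)$ \cite[II.1.4]{Se80}. Thus $h_\varphi$ extends to it. By the congruence subgroup property of $\SL_2(\ZZ[1/3])$ \cite{Se70}, $\varphi$ is negligible. By Wohlfahrt's theorem again, $h_\varphi=0$ on $\Gamma(p)$. The cocycle $\gamma\mapsto\varphi(\infty,\gamma\infty)$ also kills $n(1)$, so it vanishes on $\Gamma_1(p)$. This group has index prime to $p$. Hence the class of $\varphi$ is zero, a contradiction.
\end{proof}

Fix $\theta$ of order $3^e$ and a non-zero $P\in V_\FF$. For coprime integers $a,c$ put $\psi(a,c)=\varphi_\theta(\infty,a/c)(P)$. We call $\nu\geq 2e$ \emph{good} if $\psi(b,3^\nu)\ne0$ for some $b\equiv1\bmod L$.

\begin{lemma}\label{lem.progression}
Every infinite arithmetic progression of positive integers contains an infinite arithmetic progression of good integers.
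\end{lemma}
\begin{proof}
Put $h(\gamma)=h_{\varphi_\theta}(\gamma)(P)$ for $\gamma\in\Gamma(L)$. If $\gamma$ has first column $(a,c)$, then $h(\gamma)=\psi(a,c)$. Since $h$ kills ${}^tn(L)$,
\begin{equation}\label{eq.A1}
\psi(a,c+La)=\psi(a,c).
\end{equation}
If $\psi(b,3^\nu)\neq0$ with $\nu\ge 2e$, it follows that $\nu+i\phi(p|b|)$ is good for all $i\ge0$. So it suffices to find one good integer in a given progression.

Suppose that none of the integers $\nu_i=\nu_0+Mi$, $i\ge0$, is good. We may assume that $\nu_0\ge2e$ and $(p-1)\mid M$, so that $3^{\nu_i}$ is constant modulo $L$. Let $a\equiv a'\equiv1\bmod L$ be coprime, and solve $ac'-a'c=3^{\nu_i}$ with $L\mid c$. Take $\gamma\in\Gamma(L)$ with first column $(a,c)$. Then $\gamma^{-1}$ carries $(a',c')$ to $(b,3^{\nu_i})$ with $b\equiv1\bmod L$. By our assumption,
\[\psi(a,c)=\psi(a',c').\]
Call this common value $H_i(a,a')$. By \eqref{eq.A1}, it depends only on $a$ and on $3^{\nu_i}/a'$ modulo $a$. Equally, it depends only on $a'$ and on $3^{\nu_i}/a$ modulo $a'$.

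Now let $(a,c)\equiv(1,0)\bmod L$ be coprime. By Dirichlet's theorem, there is a prime $a'\equiv1\bmod L$ with $-a'c\equiv3^{\nu_0}\bmod a$. There is also a prime $a''\equiv a\bmod a'$ with $a''\equiv1\bmod L$ and $\gcd(a''-1,a'-1)=2L$. To get it, require $a''\equiv1+L$ modulo the $\{3,p\}$-part of $a'-1$, and $a''\equiv-1$ modulo the remaining part. Then
\[\psi(a,3^{Mi}c)=H_i(a,a')=H_i(a'',a').\]
As a function of $i$, this has the periods $a'-1$ and $a''-1$, hence the period $2L$. Put $d=\mathrm{diag}(1,3^{2LM})$. We have shown that $h(d\gamma d^{-1})=h(\gamma)$ for all $\gamma$ in a sufficiently small congruence subgroup.

Let $n_1=n(p/3^e)$. Then $d^{-1}n_1d\in\Gamma(L)$, and conjugation by this element fixes $h$. It follows that $h(n_1\gamma n_1^{-1})=h(\gamma)$ on a congruence subgroup. On the other hand, $n_1$ acts trivially on $V_\FF$ and $\varphi_\theta|n_1=\theta^{-p}\varphi_\theta$, so that $h(n_1\gamma n_1^{-1})=\theta^{-p}h(\gamma)$. Hence $h$ vanishes on a principal congruence subgroup. The same is then true with $P$ replaced by any translate under $\Gamma(3^{2e})$. These translates span $V_\FF$, so $\varphi_\theta$ is negligible. This contradicts Lemma \ref{lem.ihara}.
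\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.nonvanishing}]
Start with the positive multiples of $p-1$, and apply Lemma \ref{lem.progression} finitely many times. We obtain infinitely many $\nu\equiv0\bmod(p-1)$ which are good for both choices of $\varphi$, for all $\theta$ of order $3^e$, and for all $P=(u_1-u_2)^{s-1}u_2^{w-1-s}$ with $1\le s\le w-1$. We claim that $\bL(s,f,\bar\chi)$ is a unit for every primitive $\chi$ modulo such a $3^\nu$.

Take $\varphi$ of sign $\chi(-1)(-1)^s$, and put $\mu(x)=\varphi(\infty,x)((u_1-xu_2)^{s-1}u_2^{w-1-s})$ for $x\in\ZZ[1/3]$. This function takes values in $\FF$, has period $1$, and satisfies $\mu(-x)=\chi(-1)\mu(x)$. If the claim fails, then \eqref{eq.birch} gives
\[\sum_{a\bmod3^\nu}\chi(a)\mu(ab/3^\nu)=0\qquad\text{for all }b\equiv1\bmod L.\]
Take the trace from $\FF(\chi)$ to $\FF$. The degree is a power of $3$, and the trace of $\chi(a)$ vanishes unless $a\equiv\pm1\bmod3^{\nu-e}$. Put $\theta=\chi(1+3^{\nu-e})$, which has order $3^e$. Since $b/3^\nu\equiv1\bmod p$, we obtain
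\[0=\sum_{t\bmod3^e}\theta^t\mu\Bigl(\frac b{3^\nu}+\frac t{3^e}\Bigr)=\psi(b,3^\nu)\]
for all such $b$. This contradicts the choice of $\nu$ and proves the claim.

Finally, let $\omega_p$ be the Teichm\"uller character. By the Kummer congruence, $L(1-\kappa,\bar\chi)\equiv L(0,\bar\chi\omega_p^{\kappa-1})$ modulo the maximal ideal. Washington's theorem \cite{Wa78, Si87} states that, for a fixed odd character $\psi_0$, the value $L(0,\psi_0\psi_1)$ is a unit for all but finitely many characters $\psi_1$ of $3$-power order and conductor. So $L(1-\kappa,\bar\chi)$ is a unit for all but finitely many $\chi$ of $3$-power conductor with $\chi(-1)=(-1)^\kappa$. Any such $\chi$ of conductor $3^\nu$, with $\nu$ as above and large, has the required properties.
\end{proof}

\end{document}
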